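\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assu}[thm]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ca}{\mathcal}
\newcommand{\e}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\begin{document}

\title[Jumping SDEs under the sector condition]
{Well-posedness of degenerate jumping SDEs and non-local PDEs under the sector condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an SDE whose jump intensity is a $C^2$ function of the position. The jumps may have infinite variation, and no ellipticity, symmetry or scaling is assumed. If the symbol of the jump part satisfies the sector condition, then the SDE is well-posed in law and its Fokker-Planck equation has a unique solution for every initial law. For bounded time-independent coefficients, the closure of the operator generates a Feller semigroup. The proof rests on an inequality of Fefferman-Phong type: a pointwise comparison between the symbols of two jump operators implies the same comparison between their energy forms, up to an $L^2$ error. This inequality comes from a coupling of position and frequency that is accurate at all scales at once.
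\end{abstract}
\maketitle

\section{Introduction}

Let $\mu$ be a $\sigma$-finite measure on $\R^d_*=\R^d\setminus\{0\}$. This paper concerns a diffusion on $[0,T]$ which, when at $x$ at time $t$, jumps to $x+z$ at rate $\kappa(t,z,x)\mu(dz)$:
\begin{align}\label{SDE}
X_t=X_0&+\int_0^t b(s,X_s)ds+\int_0^t\!\int_{|z|\le1}\!\int_0^\infty z\ind_{\{u\le\kappa(s,z,X_{s-})\}}\tilde N(ds,dz,du)\\
&+\int_0^t\sigma(s,X_s)dB_s+\int_0^t\!\int_{|z|>1}\!\int_0^\infty z\ind_{\{u\le\kappa(s,z,X_{s-})\}}N(ds,dz,du).\notag
\end{align}
Here $B$ is a Brownian motion in $\R^d$, $N$ is an independent Poisson measure with intensity $ds\,\mu(dz)\,du$, and $\tilde N$ is its compensated version. The coefficients are measurable, $\kappa\ge0$, and $\sigma=a^{1/2}$ for some nonnegative symmetric matrix $a(t,x)$. The generator is $L_t=\ca A_t+\ca B_t$, where
\begin{gather*}
\ca A_t\varphi=b\cdot\nabla\varphi+\frac12\sum_{i,k}a_{ik}\partial_{ik}\varphi,\\
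\ca B_t\varphi(x)=\int\big[\varphi(x+z)-\varphi(x)-\ind_{\{|z|\le1\}}z\cdot\nabla\varphi(x)\big]\kappa(t,z,x)\mu(dz),
\end{gather*}
and the Fokker-Planck equation is
\begin{equation}\label{PDE}
\partial_tf_t=L_t^*f_t.
\end{equation}
The symbol of the jump part is
\[
q(t,x,\xi)=\int\big[1-e^{iz\cdot\xi}+i\ind_{\{|z|\le1\}}z\cdot\xi\big]\kappa(t,z,x)\mu(dz).
\]

\subsection{Main results}
The first assumption is local smoothness in $x$ together with linear growth. No regularity in $t$ or $z$ is required.

\begin{assu}\label{A1}
The coefficients $a,b,\kappa$ are of class $C^2$ in $x$. For each $R>0$, the functions $a(t,\cdot)$ and $b(t,\cdot)$ are bounded in $C^2(B(0,R))$ uniformly in $t$, and there is a measurable function $m_R$ such that
\[
\sup_{t\in[0,T]}\|\kappa(t,z,\cdot)\|_{C^2(B(0,R))}\le m_R(z),\qquad\int(1\wedge|z|^2)m_R(z)\mu(dz)<\infty.
\]
Moreover, for all $(t,x)$,
\[
|b|+|\sigma|+\Big(\int_{|z|\le1}|z|^2\kappa\,\mu(dz)\Big)^{1/2}+\int_{|z|>1}|z|\kappa\,\mu(dz)\le C(1+|x|).
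\]
\end{assu}

The second one limits the asymmetry of the jumps.

\begin{assu}\label{A2}
For each $R>0$, all $t\in[0,T]$, $|x|\le R$ and $\xi\in\R^d$,
\begin{equation}\label{O}
|\im q|+|\nabla_x\im q|\le C_R(1+|\xi|)\Big(\log(2+|\xi|)+\sqrt{\re q}\Big).
\end{equation}
\end{assu}

The following facts are checked in the appendix.

\begin{rem}\label{rem}
Grant Assumption \ref{A1}.

(i) If $\varphi\in C^2(\R^d)$ is supported in $B(0,R)$, then $\sup_t\|L_t\varphi\|_\infty\le C_R\|\varphi\|_{C^2}$.

(ii) Assumption \ref{A2} follows from the local sector condition
\begin{equation}\label{sector}
|\im q(t,x,\xi)-c(t,x)\cdot\xi|\le C_R\big(1+\re q(t,x,\xi)\big),\qquad|x|\le R,
\end{equation}
where $c$ is any vector field which is locally bounded in $C^2$, uniformly in $t$.
\end{rem}

\begin{defi}
A weak solution to \eqref{PDE} is a measurable family $(f_t)_{t\in[0,T]}$ of probability measures on $\R^d$ such that $\langle f_t,\varphi\rangle=\langle f_0,\varphi\rangle+\int_0^t\langle f_s,L_s\varphi\rangle ds$ for every $\varphi\in C_c^2(\R^d)$ and $t\in[0,T]$.
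\end{defi}

\begin{thm}\label{main}
Grant Assumptions \ref{A1} and \ref{A2}, and let $f_0$ be a probability measure on $\R^d$. Then \eqref{PDE} has exactly one weak solution $(f_t)_{t\in[0,T]}$ starting from $f_0$. The SDE \eqref{SDE} has a weak solution with $X_0\sim f_0$. This solution is unique in law, and $X_t\sim f_t$ for all $t$.
\end{thm}

The same proof gives a generation theorem.

\begin{cor}\label{feller}
Suppose that the coefficients do not depend on time, that $a,b\in C_b^2$, that $\int(1\wedge|z|^2)\|\kappa(z,\cdot)\|_{C^2_b}\mu(dz)<\infty$, and that \eqref{sector} holds on $\R^d$ with a single constant and with $c\in C_b^2$. Then the closure of $(L,C_c^\infty(\R^d))$ in $C_0(\R^d)$ generates a Feller semigroup.
\end{cor}

Assumption \ref{A2} cannot be dropped, and the power of the logarithm in it is optimal.

\begin{prop}\label{sharp}
For each $\e>0$, there are coefficients in dimension $2$, with $a=b=0$, which satisfy Assumption \ref{A1} and
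$|\im q|+|\nabla_x\im q|\le C|\xi|\log^{1+\e}(2+|\xi|)$,
and for which uniqueness fails for both \eqref{SDE} and \eqref{PDE} when $f_0=\delta_0$.
\end{prop}

The hypothesis of Theorem \ref{main} concerns symbols, whereas its proof needs inequalities between operators. Our second theorem passes from the former to the latter. Write $D_zu(x)=u(x+z)-u(x)$, and let $\|r\|_{\rm Lip}$ be the sum of $\|r\|_\infty$ and of the Lipschitz constant of $r$.

\begin{thm}\label{phase}
For every $u\in L^2(\R^d)$, there is a nonnegative measure $W_u$ on $\R^d\times\R^d$, with marginals $|u(x)|^2dx$ and $|\hat u(\xi)|^2d\xi$, which has the following property. For any $0<|z|\le1$ and any bounded Lipschitz function $r\ge0$, the quantities
\[
P=\int r(x)^2|D_zu(x)|^2dx\quad\text{and}\quad Q=\int r(x)^2|e^{iz\cdot\xi}-1|^2W_u(dx,d\xi)
\]
satisfy, for all $\e\in(0,1)$ and with $C_\e$ depending only on $d$ and $\e$,
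\begin{align}
Q&\le(1+\e)P+C_\e|z|^2\|r\|_{\rm Lip}^2\|u\|_2^2,\label{QP}\\
P&\le(1+\e)Q+C_\e|z|^2\log(2/|z|)\|r\|_{\rm Lip}^2\|u\|_2^2.\label{PQ}
\end{align}
\end{thm}

The point is that $W_u$ is nonnegative and depends neither on $z$ nor on $r$. To a time-independent kernel we associate the energy form
\[
\ca E(u)=\frac12\iint|D_zu(x)|^2\kappa(z,x)\mu(dz)dx.
\]

\begin{cor}\label{FP}
For $i=1,2$, let $\kappa_i(z,x)\mu_i(dz)$ be a kernel on $\{0<|z|\le1\}$, with symbol $q_i$ and energy form $\ca E_i$, such that
\[
\int|z|^2\log(2/|z|)\big\|\sqrt{\kappa_i(z,\cdot)}\big\|_{\rm Lip}^2\mu_i(dz)<\infty.
\]
The logarithm may be omitted for $i=2$. Let $F,G\ge0$ be measurable. If
\[
\re q_1(x,\xi)+F(x)+G(\xi)\le\re q_2(x,\xi)+C\qquad\text{for all }x,\xi\in\R^d,
\]
then for all $\e>0$ and $u\in L^2(\R^d)$,
\[
\ca E_1(u)+\int F|u|^2dx+\int G|\hat u|^2d\xi\le(1+\e)\ca E_2(u)+C_\e\|u\|_2^2.
\]
\end{cor}

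For instance, if $\re q_2(x,\xi)\ge|\xi|^\alpha-C$, then $\ca E_2(u)+\|u\|_2^2$ controls the squared $H^{\alpha/2}$ norm of $u$, however small $\alpha$ is compared with the order of the operator.

\subsection{Motivation}
Fournier and Xu \cite{FX} showed, for jumps of finite variation, that each solution of the Fokker-Planck equation is the family of marginals of a solution of the SDE. Their aim was to transfer uniqueness from the SDE to the PDE. They identified the obstacle to infinite variation: it was not known how to prove well-posedness for an SDE like \eqref{SDE}, where a compensated Poisson measure is thinned by a smooth rate. R\"ockner, Xie and Zhang \cite{RXZ} later extended the representation theorem to infinite variation. That theorem transfers uniqueness, but does not provide it.

The question is older. By Courr\`ege's theorem \cite{Co}, a Feller generator whose domain contains the test functions is a L\'evy operator with variable coefficients. The converse problem is to decide which of these operators are generators, see \cite{BSW}. For diffusions, $C^2$ coefficients suffice, with no ellipticity, by Oleinik's theory \cite{OR} or by that of Stroock and Varadhan \cite{SV}. With jumps, It\^o's method breaks down, because $\int_0^\infty|\ind_{\{u\le k\}}-\ind_{\{u\le k'\}}|^2du=|k-k'|$, so that the coefficient in \eqref{SDE} is only $1/2$-H\"older in $L^2$. The general results we know of are of three kinds.

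First, when the jumps have finite variation, one can work in $L^1$, as in Graham \cite{G}.

Second, the dependence on $x$ may come from a regular displacement of the jumps. This is It\^o's setting, and that of the degenerate theory of De Le\'on-Contreras, Gy\"ongy and Wu \cite{DGW}. Kolokoltsov \cite{Ko} constructs Feller semigroups when the L\'evy measure is Lipschitz for the distance $W_2$. A smooth rate does not give this property in general.

Third, one may assume some ellipticity. Stroock \cite{S} requires a nondegenerate diffusion. Bass and Tang \cite{BT} and Knopova, Kulik and Schilling \cite{KKS} require a nondegenerate stable-like part. The results closest to ours are those of Hoh \cite{H}, for real symbols, and of Kallsen and Kr\"uhner \cite{KK}. In the elliptic criterion of \cite{KK}, there is a fixed L\'evy exponent $\psi$ such that the real part of the symbol is bounded below by a multiple of $|\psi|$, while the symbol and its $x$-derivatives up to order $[d/2]+3$ are bounded above by a multiple of $|\psi|$. These bounds imply a sector condition. The paper \cite{KK} also has a criterion on the Fourier transform of $x\mapsto e^{-tq(x,\xi)}$, which covers some degenerate examples.

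Theorem \ref{main} keeps the sector condition and removes the ellipticity altogether, with two derivatives in every dimension. The rate may vanish on arbitrary closed sets, and the order and the directions of the jumps may change from point to point. Unlike \cite{H,KK}, we impose smoothness on the kernel rather than on the symbol, so their theorems are not formally contained in ours. Smoothness of the symbol alone would not be enough: the real analytic symbol $(1-\cos x\xi)/x^2$ does not determine a unique process \cite{KK}.

Corollary \ref{FP} is a counterpart, for jump operators, of the inequality of Fefferman and Phong \cite{FP}, by which a nonnegative classical symbol of order two defines an operator that is bounded below. See \cite{F} for the general principle that inequalities between symbols should pass to operators. The classical theory does not apply here, because the $\xi$-derivatives of $q$ need not gain decay. The zero set of $\re q(x,\cdot)$ can be a lattice, for example.

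\subsection{Strategy of the proof and plan of the paper}
We prove uniqueness for \eqref{PDE} by duality, and deduce uniqueness in law.

I. In Section \ref{sec:coupling}, we localize $u$ successively at the scales $2^{-j}$. Each localization adds an independent random kick to the frequency. This couples the positions and frequencies at all scales. A term with weight $r$ is then read at a scale proportional to $r(x)$, on which $r$ is almost constant. This proves Theorem \ref{phase}. With a single scale, it would be the usual wave packet approach to G\aa rding's inequality, see \cite{CF}.

II. Seen at frequency $\lambda$, the compensated jumps larger than $1/\lambda$ create a drift, whose Lipschitz constant may be almost of order $\lambda$. Assumption \ref{A2} says that the gradient of this drift is dominated by $\sqrt{\re q}$, at the level of symbols. In Section \ref{sec:fields}, we turn this into an inequality between operators, using the coupling and the subadditivity of $\sqrt{\re q}$.

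III. In Section \ref{sec:back}, we estimate in $L^p$ the Littlewood-Paley blocks of a solution to the backward equation. By II, the dissipation absorbs the drift up to a factor $\log\lambda$. We pay for this factor by letting the regularity index decrease in time, as Bahouri and Chemin \cite{BC} do. A commutator estimate in the spirit of \cite{DL} then gives smooth approximate solutions.

IV. In Section \ref{sec:conc}, we remove the boundedness of the coefficients and conclude.

Remark \ref{rem} and Proposition \ref{sharp} are proved in the appendix.

Let us mention what is not done. Condition \eqref{O} bears on the jump part alone, and we do not use the diffusion to compensate for asymmetric jumps. We do not know whether the power $1/2$ of $\re q$ in \eqref{O} is optimal, nor whether the logarithm in \eqref{PQ} is needed. We make no claim about pathwise uniqueness.

\subsection{Convention}
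The constants $C$ and $c>0$ may change from line to line. They depend only on $d$, $T$ and the bounds in the assumptions in force, and further dependence is shown by subscripts. Balls are closed, $\|\cdot\|_p$ is the norm of $L^p(\R^d)$, and the Fourier transform is unitary. The spectrum of a function is the support of its Fourier transform. We often use Glaeser's inequality, a consequence of Taylor's formula:
\begin{equation}\label{gl}
|\nabla F|^2\le2F\,\|\nabla^2F\|_\infty\qquad\text{for all nonnegative }F\in C^2(\R^d).
\end{equation}

\section{Coupling of position and frequency}\label{sec:coupling}

Fix a smooth real even function $\chi$, supported in $B(0,1)$, with $\|\chi\|_2=1$. For $j\ge1$ and $y=(y_1,\dots,y_j)\in(\R^d)^j$, set
\[
\delta_j=2^{-j},\qquad\chi_j(x)=\delta_j^{-d/2}\chi(x/\delta_j),\qquad\Phi_j(x,y)=\prod_{i=1}^j\chi_i(y_i-x).
\]
For each $x$, the measure $\Phi_j(x,y)^2dy$ is a probability carried by $\{|y_j-x|\le\delta_j\}$. Since $\sum_{i\le j}\delta_i^{-1}\le2\delta_j^{-1}$,
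\begin{equation}\label{Phi}
\int|\nabla_x\Phi_j(x,y)|^2dy\le\frac C{\delta_j^2},\qquad\int|\Phi_j(x+z,y)-\Phi_j(x,y)|^2dy\le\frac{C|z|^2}{\delta_j^2}.
\end{equation}

\begin{lem}\label{coupling}
Let $\|u\|_2=1$. There are random vectors $Y$, $\Xi$ and $(Y_j,\Xi_j)_{j\ge1}$ such that

(i) $Y$ has density $|u|^2$, $\Xi$ has density $|\hat u|^2$, and $|Y-Y_j|\le\delta_j$ a.s.,

(ii) $(Y_1,\dots,Y_j,\Xi_j)$ has density $p_j(y,\xi)=\big|\big(u\,\Phi_j(\cdot,y)\big)^\wedge(\xi)\big|^2$,

(iii) $K_j:=\delta_j|\Xi_j-\Xi|$ is independent of $\Xi$, and $\E[K_j^3]\le C$.
\end{lem}

\begin{proof}
Put $p_0=|\hat u|^2$ and $\gamma_j=|\hat\chi_j|^2$, which is an even probability density. For $g\in L^2$ and fixed $\xi$, the function $y\mapsto(g\,\chi_j(y-\cdot))^\wedge(\xi)$ is $(2\pi)^{-d/2}$ times the convolution of $g(x)e^{-ix\cdot\xi}$ with $\chi_j$. By Plancherel's formula, its squared $L^2$ norm is $(|\hat g|^2*\gamma_j)(\xi)$. Hence, for $j\ge0$,
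\begin{equation}\label{cons}
\int p_{j+1}(y,y_{j+1},\xi)\,dy_{j+1}=\big(p_j(y,\cdot)*\gamma_{j+1}\big)(\xi).
\end{equation}
Start with $\Xi_0=\Xi$ of density $p_0$. Suppose that the variables are built up to rank $j$ and satisfy (ii). Draw $G_{j+1}$ with density $\gamma_{j+1}$, independently of all previous variables, and set $\Xi_{j+1}=\Xi_j+G_{j+1}$. By \eqref{cons}, the law of $(Y_1,\dots,Y_j,\Xi_{j+1})$ is the corresponding marginal of $p_{j+1}$. We draw $Y_{j+1}$ according to the conditional law of $y_{j+1}$ under $p_{j+1}$, given these variables. This proves (ii) at rank $j+1$.

Point (iii) holds because $\Xi_j-\Xi=G_1+\dots+G_j$ and $\E[|G_i|^3]^{1/3}=C\delta_i^{-1}$.

By Plancherel's formula, $(Y_1,\dots,Y_j)$ has density $\int|u(x)|^2\Phi_j(x,y)^2dx$. So the sequence $(Y_j)_{j\ge1}$ has the law of $(Y'+\delta_jZ_j)_{j\ge1}$, where $Y'$ has density $|u|^2$, the $Z_j$ have density $\chi^2$, and all are independent. Thus $Y=\lim_jY_j$ exists and satisfies (i).
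\end{proof}

\begin{proof}[Proof of Theorem \ref{phase}]
We may assume that $\|u\|_2=1$. Let $W_u$ be the law of $(Y,\Xi)$. Fix $z$, a function $r$ with $\|r\|_{\rm Lip}\le1$, and $\eta\in(0,1/8]$.

{\it Step 1. Splitting the weight.} Let $\theta(t)=(1-|t|)_+$ and
\[
c_j(x)=r(x)^2\,\theta\big(j+\log_2(\eta r(x))\big),
\]
with $c_j(x)=0$ if $r(x)=0$. Then $\sum_{j\ge1}c_j=r^2$. The function $c_j$ vanishes unless $\delta_j/2<\eta r<2\delta_j$. It is bounded by $4\delta_j^2/\eta^2$, and it is $8\delta_j/\eta$-Lipschitz.

The set $J(x)=\{j:\delta_j/4<\eta r(x)<4\delta_j\}$ has at most four elements. If $|y-x|\le\delta_j$ and $j\notin J(x)$, then $c_j(y)=c_j(x)=0$. Consequently, whenever $|y-x|\le\delta_j$,
\begin{equation}\label{cj}
c_j(y)\le4\eta^{-2}\delta_j^2\ind_{\{j\in J(x)\}},\qquad|c_j(y)-c_j(x)|\le C\eta\,r(x)^2\ind_{\{j\in J(x)\}}.
\end{equation}
Introduce
\[
P'=\sum_j\E\big[c_j(Y_j)|e^{iz\cdot\Xi_j}-1|^2\big],\qquad Q'=\sum_j\E\big[c_j(Y_j)|e^{iz\cdot\Xi}-1|^2\big].
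\]
By \eqref{cj} with $x=Y$ and $y=Y_j$,
\begin{equation}\label{QQ}
|Q'-Q|\le C\eta Q.
\end{equation}

{\it Step 2. Comparison of $P$ and $P'$.} By Lemma \ref{coupling}-(ii) and Plancherel's formula,
\[
P'=\sum_j\iint c_j(y_j)\Big|\Phi_j(x,y)D_zu(x)+u(x+z)\big[\Phi_j(x+z,y)-\Phi_j(x,y)\big]\Big|^2dy\,dx.
\]
This is the squared norm of a sum of two terms in a weighted $L^2$ space. By \eqref{cj}, the squared norm of the first term differs from $P$ by at most $C\eta P$. In the second term, only the indices $j\in J(x)\cup J(x+z)$ contribute. By \eqref{cj} and \eqref{Phi}, its squared norm is at most $C\eta^{-2}|z|^2$. Therefore
\begin{equation}\label{PP}
|\sqrt{P'}-\sqrt P|\le C\eta\sqrt P+C\eta^{-1}|z|.
\end{equation}

{\it Step 3. Comparison of $P'$ and $Q'$.} Set
\[
t_j=\frac{\delta_j}{|z|}|e^{iz\cdot\Xi}-1|,\qquad t_j'=\frac{\delta_j}{|z|}|e^{iz\cdot\Xi_j}-1|,\qquad h_j=\frac{|z|^2}{\delta_j^2}c_j(Y_j).
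\]
Then $Q'=\E[\sum_jh_jt_j^2]$, $P'=\E[\sum_jh_jt_j'^2]$, $|t_j-t_j'|\le K_j$, and $\sum_jh_j\le16\eta^{-2}|z|^2$ by \eqref{cj}.

Distinguishing whether $K_j\le\eta t_j$ or not, we find, when $t_j>0$,
\[
t_j^2\le(1-\eta)^{-2}t_j'^2+\min\big(t_j^2,\ \eta^{-3}K_j^3/t_j\big).
\]
Now $t_j$ is a function of $\Xi$, of which $K_j$ is independent. The conditional expectation of the minimum given $\Xi$ is thus at most $\min(t_j^2,C\eta^{-3}/t_j)$. As $t_{j+1}=t_j/2$, the sum of these numbers over $j$ is at most $C_\eta$. Hence
\begin{equation}\label{Q'P'}
Q'\le(1-\eta)^{-2}P'+C_\eta|z|^2.
\end{equation}
Conversely, we have $t_j'\le2$ when $\delta_j<|z|$. There are at most $\log_2(1/|z|)$ other indices, and for them we use $t_j'^2\le(1+\eta)t_j^2+2\eta^{-1}K_j^2$. This gives
\begin{equation}\label{P'Q'}
P'\le(1+\eta)Q'+C_\eta|z|^2\log(2/|z|).
\end{equation}
The theorem follows from \eqref{QQ}--\eqref{P'Q'}, with $\eta$ small in terms of $\e$.
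\end{proof}

\begin{proof}[Proof of Corollary \ref{FP}]
We have $\re q_i=\frac12\int|e^{iz\cdot\xi}-1|^2\kappa_i\,\mu_i(dz)$. Apply \eqref{PQ} with $r=\sqrt{\kappa_1(z,\cdot)}$ and \eqref{QP} with $r=\sqrt{\kappa_2(z,\cdot)}$, and integrate in $z$:
\[
\ca E_1(u)\le(1+\e)\int\re q_1\,dW_u+C_\e\|u\|_2^2,\qquad\int\re q_2\,dW_u\le(1+\e)\ca E_2(u)+C_\e\|u\|_2^2.
\]
It remains to integrate the hypothesis against $W_u$, whose marginals are known, and to rename $\e$.
\end{proof}

\section{Vector fields dominated by the symbol}\label{sec:fields}

In this section there is no time variable. The measure $\mu$ is carried by $\{0<|z|\le1\}$, with $M=\int|z|^2\mu(dz)<\infty$, and each function $\sqrt{\kappa(z,\cdot)}$ is $1$-Lipschitz and bounded by $1$. We set
\[
\ell_x(\xi)=\sqrt{2\re q(x,\xi)}=\Big(\int|e^{iz\cdot\xi}-1|^2\kappa(z,x)\mu(dz)\Big)^{1/2}.
\]
By Minkowski's inequality, $\ell_x$ is subadditive. It is also even, and $\ell_x(\xi)\le\sqrt M|\xi|$.

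\begin{prop}\label{field}
Let $\lambda\ge4$ and let $V:\R^d\to\R^d$ be measurable, with
\[
|V(x)\cdot\xi|\le\log\lambda+\ell_x(\xi)\qquad\text{for all $x\in\R^d$ and }|\xi|\le(2d+2)^d\lambda.
\]
Then for every real $u\in L^2$ with spectrum in $B(0,\lambda)$, and with $C$ depending only on $d$ and $M$,
\[
\|V\cdot\nabla u\|_2^2\le C(\log\lambda)\,\ca E(u)+C(\log\lambda)^2\|u\|_2^2.
\]
\end{prop}

We first show that an approximate linear minorant of a subadditive function is close to an exact one.

\begin{lem}\label{minor}
Let $\ell:\R^d\to\R_+$ be even and subadditive, with $\ell(0)=0$. If $V\in\R^d$ satisfies $|V\cdot\xi|\le\ell(\xi)+\eta$ for $|\xi|\le\Lambda$, then there is $U\in\R^d$ such that
\[
|U-V|\le2(d+2)\eta/\Lambda\qquad\text{and}\qquad|U\cdot\xi|\le\ell(\xi)\quad\text{for }|\xi|\le\Lambda':=\Lambda/(2d+2).
\]
\end{lem}

\begin{proof}
Let $n(\zeta)$ be the infimum of $\sum_it_i\ell(\xi_i)$ over all finite representations $\zeta=\sum_it_i\xi_i$ with $t_i\ge0$ and $|\xi_i|\le\Lambda'$. This is a seminorm, and $n\le\ell$ on $B(0,\Lambda')$. By Carath\'eodory's theorem for cones in $\R^{d+1}$, representations with $d+1$ terms suffice.

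Take such a representation with $|\zeta|=\Lambda/2$, and write $t_i=k_i+s_i$ with $k_i$ an integer and $s_i\in[0,1)$. The vector $\zeta'=\sum_ik_i\xi_i$ has norm at most $\Lambda/2+(d+1)\Lambda'=\Lambda$. By subadditivity,
\[
V\cdot\zeta\le\ell(\zeta')+\eta+\sum_is_i\big(\ell(\xi_i)+\eta\big)\le\sum_it_i\ell(\xi_i)+(d+2)\eta.
\]
By homogeneity, $V\cdot\zeta\le n(\zeta)+2(d+2)\eta|\zeta|/\Lambda$ for all $\zeta$. The right-hand side is the support function of the sum of the convex set $\{U:U\cdot\zeta\le n(\zeta)\ \forall\zeta\}$ and of the ball of radius $2(d+2)\eta/\Lambda$. So $V$ belongs to this sum.
\end{proof}

\begin{proof}[Proof of Proposition \ref{field}]
Let $\ca J=\{j\ge1:\delta_j\ge\lambda^{-1}\log\lambda\}$, which has at most $\log_2\lambda$ elements. Define $\ell_{x,j}$ like $\ell_x$, with the integral restricted to $\{z:\sqrt{\kappa(z,x)}\ge4\delta_j\}$. It is even and subadditive, and
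\begin{equation}\label{ell}
\ell_{x,j}(\xi)\le\ell_x(\xi)\le\ell_{x,j}(\xi)+4\sqrt M\delta_j|\xi|,\qquad\ell_{x,j}\le2\ell_{x'}\ \text{ if }|x'-x|\le2\delta_j.
\end{equation}
In Steps 1 and 2, the point $x$ is fixed. For $0\le m\le d$, put $\Lambda_m=(2d+2)^{d-m}\lambda$ and
\begin{align*}
\ca K_m&=\{U:\ |U\cdot\xi|\le\log\lambda+\ell_x(\xi)\text{ for }|\xi|\le\Lambda_m\},\\
\ca S_{m,j}&=\{U:\ |U|\le\delta_j,\ |U\cdot\xi|\le\ell_{x,j}(\xi)\text{ for }|\xi|\le\Lambda_m\}.
\end{align*}
Let $\ca T_m$ be the convex hull of $B(0,\lambda^{-1}\log\lambda)$ and of the sets $\ca S_{m,j}$, $j\in\ca J$. The sets $\ca K_m$ and $\ca T_m$ are convex, symmetric and nondecreasing in $m$, and $\ca T_m\subset C\ca K_m$. By assumption, $V(x)\in\ca K_0$.

{\it Step 1. If $m<d$ and $V\in\ca K_m$, there is $U\in C\ca T_{m+1}$ with $|U-V|\le|V|/2$.}
Put $C_1=2(d+2)(1+4\sqrt M)$, and note that $|V|\le1+\sqrt M\le C_1$. If $|V|\le4C_1\lambda^{-1}\log\lambda$, take $U=V$. Otherwise, there is $j\in\ca J$ with $|V|/4<C_1\delta_j\le|V|/2$. By \eqref{ell},
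\[
|V\cdot\xi|\le\ell_{x,j}(\xi)+(1+4\sqrt M)\delta_j\Lambda_m\qquad\text{for }|\xi|\le\Lambda_m.
\]
Lemma \ref{minor} gives $U$ such that $|U-V|\le C_1\delta_j\le|V|/2$ and $|U\cdot\xi|\le\ell_{x,j}(\xi)$ for $|\xi|\le\Lambda_{m+1}$. Since $|U|\le6C_1\delta_j$, we have $U\in6C_1\ca S_{m+1,j}$.

{\it Step 2. We have $V(x)\in C\ca T_d$.}
Starting from $V_0=V(x)$, we build vectors $V_m$ and nonzero orthogonal vectors $e_1,\dots,e_m$ such that, for all $i\le m$,
\[
V_m\perp e_i,\qquad|V_m|\le2|e_i|,\qquad e_i\in C\ca T_m,\qquad V_0-V_m\in C\ca T_m.
\]
We stop when $V_m=0$. This happens for some $m\le d$, so the constants grow only a bounded number of times, and the claim follows.

Suppose that $V_m\ne0$. Since $V_m\in C\ca K_m$, Step 1 gives $U\in C\ca T_{m+1}$ with $|U-V_m|\le|V_m|/2$. Set
\[
e_{m+1}=U-\sum_{i\le m}\frac{U\cdot e_i}{|e_i|^2}e_i,\qquad V_{m+1}=V_m-\frac{V_m\cdot e_{m+1}}{|e_{m+1}|^2}e_{m+1}.
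\]
The coefficients in the first formula are bounded by $3$, so that $e_{m+1}\in C\ca T_{m+1}$. The vector $e_{m+1}-V_m$ is an orthogonal projection of $U-V_m$, whence $|e_{m+1}|\ge|V_m|/2$. The coefficient in the second formula is thus bounded by $2$. As $|V_{m+1}|\le|V_m|$, the four properties hold at rank $m+1$.

{\it Step 3. Use of the coupling.} Assume that $\|u\|_2=1$. For $y\in\R^d$, define the seminorm
\[
n_{j,y}(\zeta)=\sup\big\{|U\cdot\zeta|:\ |U|\le\delta_j,\ |U\cdot\xi|\le2\ell_{x'}(\xi)\text{ for }|\xi|\le\lambda,\ |x'-y|\le\delta_j\big\}.
\]
It is upper semicontinuous in $(y,\zeta)$. If $|y-x|\le\delta_j$, then by \eqref{ell} all the elements of $\ca S_{d,j}$ are admissible in this supremum. Step 2 therefore implies that
\[
|V(x)\cdot\nabla u(x)|^2\le C\frac{(\log\lambda)^2}{\lambda^2}|\nabla u(x)|^2+C\sum_{j\in\ca J}\int n_{j,y_j}(\nabla u(x))^2\Phi_j(x,y)^2dy.
\]
We integrate in $x$. The first term contributes at most $C(\log\lambda)^2$. It remains to prove that the integral $I_j$ of the $j$-th term is at most $C(1+\ca E(u))$.

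By \eqref{Phi} and since $n_{j,y}(\zeta)\le\delta_j|\zeta|$,
\[
I_j\le C+2\iint n_{j,y_j}\big(\nabla_x[u(x)\Phi_j(x,y)]\big)^2dx\,dy.
\]
By John's theorem, every seminorm on $\R^d$ is within a factor $\sqrt d$ of a Euclidean seminorm. For fixed $y$, we may thus use Plancherel's formula at the cost of a factor $d$. With Lemma \ref{coupling}, this gives
\[
I_j\le C+C\,\E[n_{j,Y_j}(\Xi_j)^2]\le C+C\,\E[n_{j,Y_j}(\Xi)^2]+C\,\E[K_j^2].
\]
Since $|\Xi|\le\lambda$ and $|Y-Y_j|\le\delta_j$, we have $n_{j,Y_j}(\Xi)\le2\ell_Y(\Xi)$. Finally, integrating \eqref{QP} against $\mu$ shows that $\E[\ell_Y(\Xi)^2]\le C(1+\ca E(u))$.
\end{proof}

\section{Study of the backward equation}\label{sec:back}

Throughout this section, we fix $p=4d$ and we work with bounded coefficients.

\begin{assu}\label{Ab}
The functions $a(t,\cdot)$ and $b(t,\cdot)$ are bounded in $C_b^2$ uniformly in $t$, we have $\int(1\wedge|z|^2)\mu(dz)<\infty$, the function $\kappa$ is $C^2$ in $x$ with $\kappa$, $|\nabla_x\kappa|$ and $|\nabla_x^2\kappa|$ bounded by $1$, and \eqref{O} holds with a constant independent of $R$.
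\end{assu}

By \eqref{gl}, $|\nabla_x\kappa|\le\sqrt{2\kappa}$. So Section \ref{sec:fields} applies, at each fixed time, to the jumps of size at most $1$. Below, $\ca E$ and $\ell_x$ refer to these jumps only. We omit the time variable when it is fixed, and we write $\partial_lL$ for the operator obtained from $L$ by replacing $a,b,\kappa$ with their derivatives in $x_l$.

\begin{lem}\label{matrix}
Suppose that $a(x)$ is positive definite for all $x$, and let $H(x)$ be the symmetric solution of $aH+Ha=\partial_la$. Then $|Ha^{1/2}|+|\nabla(aH)|\le C$, where $C$ depends only on $d$ and $\|\nabla^2a\|_\infty$.
\end{lem}

\begin{proof}
Fix $x$ and an orthonormal basis $(e_i)$ in which $a(x)={\rm diag}(s_i^2)$, with $s_i>0$. Apply \eqref{gl} to $e\cdot ae$ with $e=e_i\pm e_k$. We get $|\nabla a_{ik}(x)|\le C(s_i+s_k)$, whence
\[
|H_{ik}|=\frac{|\partial_la_{ik}|}{s_i^2+s_k^2}\le\frac C{s_i+s_k}.
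\]
This bounds $Ha^{1/2}$. It also shows that $Z=(\partial_ma)H$ satisfies $|Z_{ik}|\le C(1+s_i/s_k)$. Differentiating the equation for $H$, we find $a\,\partial_mH+\partial_mH\,a=\partial_{ml}a-Z-Z^*$. Hence, at $x$,
\[
\partial_m(aH)_{ik}=Z_{ik}+s_i^2\partial_mH_{ik}=\frac{s_k^2Z_{ik}-s_i^2Z_{ki}+s_i^2\partial_{ml}a_{ik}}{s_i^2+s_k^2},
\]
which is bounded.
\end{proof}

The next lemma is the only place where \eqref{O} is used.

\begin{lem}\label{energy}
Suppose that $a$ is positive definite. Let $\lambda\ge2$, and let $v,w_1,\dots,w_d\in L^p$ be real, with spectrum in $B(0,\lambda)$. Put $\alpha=\|v\|_p$ and $\omega=\lambda\sum_l\|w_l\|_p$. Then
\[
\int v^{p-1}\Big(Lv-\sum_{l=1}^d(\partial_lL)w_l\Big)dx\le C(\log\lambda)\,\alpha^{p-2}(\alpha+\omega)^2,
\]
where $C$ does not depend on a lower bound for $a$.
\end{lem}

\begin{proof}
The jumps larger than $1$ contribute operators that are bounded on $L^p$, and they change $q$ and $\nabla_xq$ by bounded functions. We may thus discard them. All the functions below are smooth, and Bernstein's inequality $\|z\cdot\nabla w\|_p\le\lambda|z|\|w\|_p$ justifies the integrations by parts.

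{\it Step 1. The dissipation.} Write $v_z(x)=|v(x)|+|v(x+z)|$ and
\[
\ca D=\int v^{p-2}\nabla v\cdot a\nabla v\,dx+\iint v_z^{p-2}|D_zv|^2\kappa\,\mu(dz)dx.
\]
Since $p$ is even, $t^p-s^p-ps^{p-1}(t-s)\ge c(|s|+|t|)^{p-2}(t-s)^2$ for all real $s,t$. Hence $p\int v^{p-1}Lv\le\int L(v^p)-c\ca D$. Next, $\int\ca A(v^p)\le C\alpha^p$ by integration by parts, while
\[
\int\ca B(v^p)dx=\iint v(x)^p\big[\kappa(z,x-z)-\kappa(z,x)+z\cdot\nabla_x\kappa(z,x)\big]dx\,\mu(dz)\le C\alpha^p.
\]
Thus $\int v^{p-1}Lv\le C\alpha^p-c\ca D$. By Young's inequality, it suffices to prove that for each $l$, with $w=w_l$,
\begin{equation}\label{goal}
\Big|\int v^{p-1}(\partial_lL)w\,dx\Big|\le C\omega\,\alpha^{p/2-1}\Big(\sqrt{\ca D\log\lambda}+\alpha^{p/2}\log\lambda\Big).
\end{equation}

{\it Step 2. The local part.} The term with $\partial_lb$ is at most $C\alpha^{p-1}\omega$. With $H$ as in Lemma \ref{matrix}, the term with $\partial_la$ equals
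\[
\sum_{i,k}\int v^{p-1}(aH)_{ik}\partial_{ik}w=-(p-1)\int v^{p-2}(Ha\nabla v)\cdot\nabla w-\sum_{i,k}\int v^{p-1}\partial_i(aH)_{ik}\partial_kw.
\]
By Lemma \ref{matrix} and H\"older's inequality, its absolute value is at most $C\omega(\alpha^{p/2-1}\sqrt{\ca D}+\alpha^{p-1})$.

{\it Step 3. Extraction of a drift.} Let $\lambda'=p\lambda/2$ and $\Lambda=(2d+2)^d\lambda'$. We claim that
\begin{equation}\label{wz}
D_zw-z\cdot\nabla w=D_zw^z-\ind_{\{|z|>1/\Lambda\}}z\cdot\nabla w,\qquad\text{with }\|w^z\|_p\le C|z|\omega.
\end{equation}
If $|z|>1/\Lambda$, take $w^z=w$. Otherwise, $\Gamma=z\cdot\nabla$ has norm at most $\lambda|z|\le1$ on the space of $L^p$ functions with spectrum in $B(0,\lambda)$, and $D_z=e^\Gamma-1$ there. The function $g(\zeta)=1-\zeta/(e^\zeta-1)$ is analytic for $|\zeta|<2\pi$ and vanishes at $0$. So $w^z=g(\Gamma)w$ is suitable.

Write $k(x)=\partial_l\kappa(z,x)$. By a change of variables,
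\[
\int kv^{p-1}D_zw^z\,dx=-\int w^z(x+z)\big[k(x)D_z(v^{p-1})(x)+v(x+z)^{p-1}D_zk(x)\big]dx.
\]
We have $|k|\le\sqrt{2\kappa}$, $|D_zk|\le|z|$ and $|D_z(v^{p-1})|\le Cv_z^{p-2}|D_zv|$. By H\"older's inequality, the last integral is bounded by
\[
C|z|\omega\,\alpha^{p/2-1}\Big(\int v_z^{p-2}|D_zv|^2\kappa\,dx\Big)^{1/2}+C|z|^2\omega\,\alpha^{p-1}.
\]
After integration against $\mu$, this contributes at most $C\omega(\alpha^{p/2-1}\sqrt{\ca D}+\alpha^{p-1})$. What remains of \eqref{wz} is
\[
I=-\Lambda\int v^{p-1}V\cdot\nabla w\,dx,\qquad\text{where }V(x)=\frac1\Lambda\int_{|z|>1/\Lambda}z\,\partial_l\kappa(z,x)\mu(dz).
\]

{\it Step 4. Control of the drift.} By the definition of $q$,
\[
\Lambda V(x)\cdot\xi=\partial_l\im q(x,\xi)+\int\big[\sin(z\cdot\xi)-\ind_{\{|z|\le1/\Lambda\}}z\cdot\xi\big]\partial_l\kappa(z,x)\mu(dz).
\]
For $|\xi|\le\Lambda$, the bracket is bounded by $\Lambda|z||e^{iz\cdot\xi}-1|$. Indeed, $|\sin t|\le|e^{it}-1|$ for all $t$, and $|t-\sin t|\le|t||e^{it}-1|$ for $|t|\le1$. By the Cauchy-Schwarz inequality, the integral is at most $C\Lambda\ell_x(\xi)$. With \eqref{O}, we obtain
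\[
|V(x)\cdot\xi|\le C\big(\log\lambda'+\ell_x(\xi)\big)\qquad\text{for }|\xi|\le\Lambda.
\]
As $p/2$ is an integer, $u=v^{p/2}$ has spectrum in $B(0,\lambda')$. Moreover, $\ca E(u)\le C\ca D$ and $\|u\|_2=\alpha^{p/2}$. Proposition \ref{field} gives
\[
\|V\cdot\nabla u\|_2\le C\Big(\sqrt{\ca D\log\lambda}+\alpha^{p/2}\log\lambda\Big).
\]
Finally, $|{\rm div}\,V|\le C\int|z|^2\mu(dz)$, and an integration by parts shows that
\[
I=\Lambda\int w\Big(\frac{2(p-1)}p\,v^{p/2-1}\,V\cdot\nabla u+v^{p-1}{\rm div}\,V\Big)dx.
\]
H\"older's inequality now gives \eqref{goal}.
\end{proof}

Let $\rho$ be a real even Schwartz function with spectrum in $B(0,2)$, such that $\int\rho(y)e^{-iy\cdot\xi}dy=1$ for $|\xi|\le1$. For $n\ge0$, put
\[
\rho_n(y)=2^{nd}\rho(2^ny),\qquad S_nu=\rho_n*u,\qquad M_{n,l}u=(y_l\rho_n)*u,\qquad\Delta_n=S_n-S_{n-1}.
\]
Operators with index $-1$ are zero. The multiplier of $M_{n,l}$ is supported in $\{2^n\le|\xi|\le2^{n+1}\}$, where that of $\Delta_n+\Delta_{n+1}$ equals $1$. Hence, for $r\in\{p,\infty\}$,
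\begin{equation}\label{Mn}
\|M_{n,l}u\|_r\le C2^{-n}\big(\|\Delta_nu\|_r+\|\Delta_{n+1}u\|_r\big).
\end{equation}

\begin{lem}\label{comm}
For $u\in W^{2,p}(\R^d)$ and $r\in\{p,\infty\}$,
\[
S_nLu=LS_nu-\sum_l(\partial_lL)M_{n,l}u+R_nu,\qquad\|R_nu\|_r\le C\sum_{i\ge0}\min(1,4^{i-n})\|\Delta_iu\|_r.
\]
\end{lem}

\begin{proof}
The operator $L$ is an integral, against a finite measure, of operators $k(x)\Theta$. Here $\|k\|_{C_b^2}\le C$, and $\Theta$ is one of $\partial_m$, $\partial_{mm'}$, $|z|^{-2}(D_z-z\cdot\nabla)$ with $|z|\le1$, or $D_z$ with $|z|>1$. Each $\Theta$ commutes with convolutions, and $g=\Theta\Delta_iu$ satisfies $\|g\|_r\le C4^i\|\Delta_iu\|_r$. It is therefore enough to show that
\[
\ca R(x)=\int\rho_n(y)\big[k(x-y)-k(x)+y\cdot\nabla k(x)\big]g(x-y)dy
\]
satisfies $\|\ca R\|_r\le C\min(4^{-n},4^{-i})\|g\|_r$. Taylor's formula gives the bound with $4^{-n}$, which suffices if $i\le n+3$. If $i\ge n+4$, then $S_ng$, $M_{n,l}g$ and $S_n(g\,S_{i-3}k)$ vanish, by inspection of the spectra. So $\ca R=S_n\big((k-S_{i-3}k)g\big)$, and we conclude since $\|k-S_{i-3}k\|_\infty\le C4^{-i}$.
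\end{proof}

Let $\ca W=\bigcap_kW^{k,p}(\R^d)$. Its elements and all their derivatives vanish at infinity.

\begin{prop}\label{back}
Grant Assumption \ref{Ab}. Let $t\in(0,T]$, $\eta>0$ and let $\varphi\in\ca W$ be real. There is a function $U_s=\varphi-\int_s^t\dot U_\tau d\tau$, $s\in[0,t]$, with $U_s\in\ca W$ and with $\dot U$ measurable and bounded in $C_b^2$, such that
\[
\|\dot U_s+L_sU_s\|_\infty\le\eta\qquad\text{and}\qquad\|U_s\|_\infty\le\|\varphi\|_\infty+\eta t.
\]
\end{prop}

\begin{proof}
For the first inequality, it suffices to build $U$ on $[(t-t_0)_+,t]$, for some $t_0>0$ independent of $t,\varphi,\eta$. We can then restart from the left endpoint and concatenate. It also suffices to obtain it for a.e.\ $s$, since $\dot U$ can be modified on a null set of times.

{\it Step 1. A viscous equation.} For $\e\in(0,1)$, let $L^\e$ be the operator with $a+\e I_d$ in place of $a$. Let $W_p^{1,2}$ be the space of functions $u$ on $(0,t)\times\R^d$ with $u,\partial_su,\nabla^2u\in L^p$. We use the following result \cite{Kr}. If a local operator $\ca A$ has bounded measurable coefficients, and if its diffusion matrix is uniformly elliptic and uniformly continuous in $x$, uniformly in time, then $\partial_s+\ca A$ is an isomorphism from $\{u\in W_p^{1,2}:u_t=0\}$ onto $L^p$.

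Splitting the jumps according to their size, we see that $\|\ca B_su\|_p\le\gamma\|\nabla^2u\|_p+C_\gamma\|u\|_p$ for every $\gamma>0$. By Gronwall's lemma and the method of continuity, $\partial_s+L^\e$ is also an isomorphism. Hence there is $u\in W_p^{1,2}$ such that
\[
\partial_su+L_s^\e u=0,\qquad u_t=\varphi.
\]

{\it Step 2. An estimate uniform in $\e$.} Let $v_j=\Delta_ju$. By Lemma \ref{comm},
\[
-\partial_sv_j=L^\e v_j-\sum_l(\partial_lL^\e)(M_{j,l}-M_{j-1,l})u+(R_j-R_{j-1})u.
\]
Multiply by $v_j^{p-1}$ and integrate. By \eqref{Mn} and Lemma \ref{energy} with $\lambda=2^{j+1}$, for a.e.\ $s$,
\[
-\frac d{ds}\|v_j\|_p^p\le C(j+1)\sum_{|i-j|\le1}\|v_i\|_p^p+C\|v_j\|_p^{p-1}\sum_i\min(1,4^{i-j})\|v_i\|_p.
\]
For some $\beta>0$ to be chosen, put $t_0=1/(4\beta)$, $\nu(s)=7/4-\beta(t-s)$ and $x_j(s)=2^{j\nu(s)}\|v_j(s)\|_p$. If $t-s\le t_0$, then $\nu(s)\in[3/2,7/4]$, so that
\[
-\frac d{ds}x_j^p\le-\beta p(\log2)\,jx_j^p+C(j+1)\sum_{|i-j|\le1}x_i^p+Cx_j^{p-1}\sum_i2^{-|i-j|/4}x_i,
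\]
where $C$ does not depend on $\beta$. Since $u\in W_p^{1,2}$ and $\nu\le7/4$, the function $\sum_j(j+1)x_j^p$ is integrable in time, and we may sum over $j$. Choosing $\beta$ large enough, we get $-\frac d{ds}\sum_jx_j^p\le C\sum_jx_j^p$. Therefore $x_j(s)\le C_\varphi$. By Bernstein's inequality and since $d/p=1/4$,
\begin{equation}\label{holder}
\|\Delta_ju_s\|_\infty\le C_\varphi2^{-5j/4}\qquad\text{for all $j\ge0$ and }s\in[(t-t_0)_+,t].
\end{equation}

{\it Step 3. Regularization.} By \eqref{holder}, \eqref{Mn} and Lemma \ref{comm} with $r=\infty$,
\[
\|S_nL^\e u-L^\e S_nu\|_\infty\le C4^n\sum_l\|M_{n,l}u\|_\infty+\|R_nu\|_\infty\le C_\varphi2^{-n/4}.
\]
Take $\e=8^{-n}$ and $U=S_nu+(\varphi-S_n\varphi)$. Then $U_t=\varphi$ and $U_s\in\ca W$. The function $\dot U=-S_nL^\e u$ is bounded and has bounded spectrum, so it is bounded in $C_b^2$. Moreover,
\[
\|\dot U_s+L_sU_s\|_\infty\le C_\varphi\big(2^{-n/4}+\e4^n\big)+C\|\varphi-S_n\varphi\|_{C_b^2},
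\]
which is smaller than $\eta$ for large $n$.

{\it Step 4. The maximum principle.} If $\sup U_s>0$, this supremum is attained at some $x$, and $L_\tau U_s(x)\le0$ for all $\tau$. Since $U$ is Lipschitz in time with values in $C_b^2$,
\[
\sup U_s\le U_{s+h}(x)+\int_s^{s+h}\big(L_\tau U_\tau(x)+\eta\big)d\tau\le\sup U_{s+h}+\eta h+C_Uh^2.
\]
The resulting bound also holds if $\sup U_s=0$, since $U_{s+h}$ vanishes at infinity. Summing over a subdivision and letting $h\to0$, we get $\sup U_s\le\|\varphi\|_\infty+\eta t$. The same argument applies to $-U$.
\end{proof}

\section{Conclusion}\label{sec:conc}

\begin{proof}[Proof of Theorem \ref{main}]
For $R>0$, let $\zeta_R$ be smooth, with $\ind_{B(0,R)}\le\zeta_R\le\ind_{B(0,R+1)}$. The operator $\zeta_R^2L_t$ satisfies Assumption \ref{Ab}. Indeed, we may multiply $\mu$ and divide $\zeta_R^2\kappa$ by $C_Rm_{R+1}(z)$. The new symbol is $\zeta_R^2q$, and it satisfies \eqref{O} globally because $\zeta_R^2+|\nabla\zeta_R^2|\le C_R\zeta_R$.

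Let $\Psi(x)=(1+|x|^2)^{1/2}$. Since $|\nabla\Psi|\le1$ and $|\nabla^2\Psi|\le C/\Psi$, the growth condition gives $L_t\Psi\le C_0\Psi$. So $\Psi_s=e^{-C_0s}\Psi$ satisfies $(\partial_s+L_s)\Psi_s\le0$.

{\it Step 1. Uniqueness for \eqref{PDE}.} Fix $t\in(0,T]$, $\varphi\in C_c^\infty(\R^d)$ and $\eta\in(0,1/T)$. Put $A=\|\varphi\|_\infty+1$ and $R=2Ae^{C_0T}/\eta$. Let $U$ be given by Proposition \ref{back} for the operator $\zeta_R^2L$, so that $|U|\le A$. Let $\theta$ be smooth and convex, with $0\le\theta'\le1$ and $(y-\eta)_+\le\theta(y)\le y_+$. For either choice of sign, set
\[
F_s=\pm U_s+A-\eta\Psi_s,\qquad\psi_s=\theta(F_s).
\]
Both $\psi_s$ and $\theta'(F_s)$ vanish outside $B(0,R)$, and $\zeta_R=1$ on this ball. By convexity, $L_s\theta(F_s)\ge\theta'(F_s)L_sF_s$. Hence, on the whole of $\R^d$,
\[
(\partial_s+L_s)\psi_s\ge\theta'(F_s)(\partial_s+L_s)F_s\ge-\eta.
\]
Let $(f_s)$ be a weak solution starting from $f_0$. The functions $\partial_s\psi_s$ are supported in $B(0,R)$ and bounded in $C^2$. Apply the weak formulation to $\psi_0$ on $[0,t]$ and to $\partial_s\psi_s$ on $[s,t]$. By Remark \ref{rem}-(i) and Fubini's theorem,
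\[
\langle f_t,\psi_t\rangle=\langle f_0,\psi_0\rangle+\int_0^t\langle f_s,(\partial_s+L_s)\psi_s\rangle ds\ge\langle f_0,\psi_0\rangle-\eta T.
\]
Now $\psi_t\le\pm\varphi+A$ and $\psi_0\ge\pm U_0+A-\min(\eta\Psi,2A)-\eta$. Using both signs, we find
\[
\big|\langle f_t,\varphi\rangle-\langle f_0,U_0\rangle\big|\le\eta(1+T)+\big\langle f_0,\min(\eta\Psi,2A)\big\rangle.
\]
The function $U_0$ does not depend on the solution, and the right-hand side tends to $0$ with $\eta$. So two weak solutions starting from $f_0$ coincide.

{\it Step 2. Existence.} Let $L^n$ be $\zeta_n^2L$ with $\mu$ restricted to $\{|z|>1/n\}$. Its jump rate is bounded. Its drift, compensator included, is Lipschitz, and so is the square root of its diffusion matrix \cite[Theorem 5.2.3]{SV}. A process $X^n$ with generator $L^n$ and initial law $f_0$ is thus obtained by solving a continuous SDE between consecutive jumps.

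We still have $L^n\Psi\le C\Psi$ uniformly in $n$, so that $e^{-Ct}\Psi(X_t^n)$ is a supermartingale given $X_0^n$. The variables $\sup_{[0,T]}|X^n|$ are therefore tight. The characteristics are locally bounded uniformly in $n$, so Aldous' criterion applies: $(X^n)$ is tight in $\mathbb D([0,T],\R^d)$, and its limit points have no fixed jump time.

For $\varphi\in C_c^2$, the function $L_t\varphi$ is bounded and continuous in $x$, and $L_t^n\varphi\to L_t\varphi$ boundedly and locally uniformly in $(t,x)$. So any limit point $X$ solves the martingale problem for $(L_t)$ on $C_c^2$. Such solutions are exactly the weak solutions to \eqref{SDE}, see \cite[Theorems II.2.42 and III.2.26]{JS}. Taking expectations, we see that their marginals solve \eqref{PDE}.

{\it Step 3. Uniqueness in law.} Step 1 applies to any initial time and any initial law. So the one-dimensional marginals of a solution to the martingale problem are always determined by its initial law. This implies uniqueness in law, by the usual conditioning argument \cite[Chap.~4, Theorem 4.2]{EK}.
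\end{proof}

\begin{proof}[Proof of Corollary \ref{feller}]
After normalizing $\mu$, Assumption \ref{Ab} holds for every $T$, by the proof of Remark \ref{rem}-(ii). The operator $L$ maps $C_c^\infty$ into $C_0$ and satisfies the positive maximum principle. By the Hille-Yosida-Ray theorem \cite[Chap.~4, Theorem 2.2]{EK}, it suffices to show that $(1-L)C_c^\infty$ is dense in $C_0$.

Let $m$ be a finite signed measure which annihilates this space. By density, $\langle m,L\psi\rangle=\langle m,\psi\rangle$ for all $\psi\in\ca W$. With $U$ as in Proposition \ref{back}, the derivative of $e^s\langle m,U_s\rangle$ is $e^s\langle m,\dot U_s+LU_s\rangle$. Hence
\[
e^t|\langle m,\varphi\rangle|\le\|m\|_{TV}\big(\|\varphi\|_\infty+\eta t+\eta e^t\big).
\]
Letting $\eta\to0$ and then $t\to\infty$, we get $m=0$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Remark \ref{rem}]
For (i), the bound is clear when $|x|\le2R+2$. For larger $|x|$, only the jumps with $|z|\ge|x|/2>1$ can reach the support of $\varphi$. So
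\[
|L_t\varphi(x)|\le\frac{2\|\varphi\|_\infty}{|x|}\int_{|z|>1}|z|\kappa(t,z,x)\mu(dz)\le C\|\varphi\|_\infty.
\]
For (ii), fix $t$ and $\xi$. With the constant of \eqref{sector} on $B(0,R+1)$, the functions
\[
F_\pm=C_{R+1}(1+\re q)\pm(\im q-c\cdot\xi)
\]
take values between $0$ and $2C_{R+1}(1+\re q)$ on this ball. Their $C^2$ norms there are at most $K=C'_R(1+|\xi|)^2$. For $x\in B(0,R)$, Taylor's formula with a step of length $\sqrt{F_\pm(x)/K}\le1$ gives $|\nabla F_\pm(x)|\le2\sqrt{KF_\pm(x)}$. This also holds when $F_\pm(x)=0$, since $x$ is then a minimum point. Considering $F_+-F_-$, we get
\[
|\nabla_x\im q|\le C_R(1+|\xi|)\sqrt{1+\re q}.
\]
The same bound for $|\im q|$ follows from \eqref{sector}, since $\re q\le C_R(1+|\xi|)^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
As in the examples of \cite{KK}, the process keeps some arithmetic information from scale to scale. Here it is carried by the compensator.

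Let $T=1$. For $n\ge10$, let $e_n=(1,0)$ if $n$ is odd and $e_n=(0,1)$ if $n$ is even, and put $z_n=2^{-n}e_n$, $G_n=3\cdot2^{n-1}$ and $t_n=n^{-\e}$. Let $g_n$ be a smooth probability density supported in $(t_{n+1},t_n)$, with $g_n\le C_\e n^{1+\e}$. Let $h\in C_b^\infty(\R)$ satisfy $0\le h\le4$ and $h(y)=2-y$ on $[-1,1]$. We set
\[
\mu=\sum_{n\ge10}\delta_{z_n},\qquad\kappa(t,z_n,x)=G_n\,g_n(t)\,h(x\cdot e_{n+1}).
\]
Assumption \ref{A1} holds because $\sum_n2^{-n}n^{1+\e}<\infty$. For $t\in[t_{n+1},t_n]$, since $|y-\sin y|\le2\min(|y|,y^2)$,
\[
|\im q|+|\nabla_x\im q|\le C_\e|\xi|\,n^{1+\e}\min(1,2^{-n}|\xi|)\le C_\e|\xi|\log^{1+\e}(2+|\xi|).
\]
For $k>10$ and $\vartheta\in\{0,1/2\}$, let $X^k$ be equal to $\vartheta z_k$ on $[0,t_k]$ and solve \eqref{SDE} on $[t_k,1]$, where the jump rate is bounded. It is a martingale with variance at most $\sum_{n\ge10}4G_n4^{-n}<2^{-6}$. By Doob's inequality, it stays in $B(0,1)$ with probability at least $15/16$.

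Work on this event, and let $10\le n<k$. During $[t_{n+1},t_n]$, the coordinate $y=X^k\cdot e_{n+1}$ is constant, while $2^nX^k\cdot e_n$ increases by an integer minus $G_n(2-y)$. Define
\[
\Theta_n(x)=2^nx\cdot e_n+2^{n-1}x\cdot e_{n+1}.
\]
Since $G_n+2^{n-1}=2^{n+1}$ and $e_{n+2}=e_n$, we obtain $\Theta_n(X^k_{t_n})=\Theta_{n+1}(X^k_{t_{n+1}})$ modulo $1$. As $\Theta_k(X^k_{t_k})=\vartheta$, it follows that
\[
\E\big[\cos\big(2\pi\Theta_{10}(X^k_{t_{10}})\big)\big]\ \text{ is at least $7/8$ if $\vartheta=0$, and at most $-7/8$ if $\vartheta=1/2$.}
\]
Let $k\to\infty$. The compactness argument in Step 2 of the proof of Theorem \ref{main} does not use Assumption \ref{A2}, and it applies to the generators $\ind_{\{t>t_k\}}L_t$. It provides two weak solutions to \eqref{SDE} starting from $0$, whose laws at time $t_{10}$ differ. Their marginals are two different weak solutions to \eqref{PDE}.
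\end{proof}

\end{document}
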